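\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{te}{Theorem}[section]
\newtheorem{lem}[te]{Lemma}
\newtheorem{pr}[te]{Proposition}
\newtheorem{co}[te]{Corollary}
\newtheorem{con}[te]{Conjecture}
\theoremstyle{remark}
\newtheorem{re}[te]{Remark}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\Dc{{\mathcal D}}
\def\Ec{{\mathcal E}}
\def\Nc{{\mathcal N}}
\def\Pc{{\mathcal P}}
\def\Tc{{\mathcal T}}

\begin{document}

\title[Weyl's inequality in degree five]{On Weyl's inequality for polynomials of degree five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We improve Weyl's inequality in degree five. When the leading coefficient has a rational approximation with denominator between $N^2$ and $N^3$, the classical bound $N^{15/16+\epsilon}$ is replaced with $N^{67/72+\epsilon}$, uniformly in the other coefficients. For fifth powers we obtain $N^{14/15+\epsilon}$ on all minor arcs, and we deduce that $\min_{n\le N}\|\alpha n^5\|=O(N^{-1/15+\epsilon})$ for every real $\alpha$. The proof combines $L^{12}$ square root cancellation for the twisted cubic with a spacing estimate for cubic phases restricted to arithmetic progressions.
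\end{abstract}

\maketitle

\section{Introduction}

We consider real polynomials
$$f(x)=\alpha x^5+\alpha_4x^4+\alpha_3x^3+\alpha_2x^2+\alpha_1x,$$
together with integers $a$ and $q\ge 1$ such that
\begin{equation}
\label{dio}
\Big|\alpha-\frac aq\Big|\le \frac1{q^2},\qquad (a,q)=1.
\end{equation}
Nothing is assumed about $\alpha_1,\ldots,\alpha_4$, and no implicit constant will depend on $f$. With $e(z)=e^{2\pi iz}$, the object of study is the Weyl sum
$$S_N(f)=\sum_{1\le n\le N}e(f(n)).$$
The following is expected to hold, see \cite[Chapter 3]{Mo}.

\begin{con}
\label{conj}
Under assumption \eqref{dio} we have
$$|S_N(f)|\lesssim_\epsilon N^{1+\epsilon}\Big(\frac1q+\frac q{N^5}\Big)^{1/5}.$$
\end{con}

Here $X\lesssim Y$ means that $X\le CY$ for an absolute constant $C$, and $X\lesssim_\epsilon Y$ allows $C$ to depend on $\epsilon>0$. We use $X\sim Y$ for a two-sided bound, and $\|x\|$ for the distance from $x$ to $\Z$. The integer $N$ is always taken to be large.
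\smallskip

For $q\sim N^{5/2}$ the conjecture predicts square root cancellation. What is known is much weaker. Weyl's differencing method \cite{We}, in the form given in \cite[Lemma 2.4]{Va}, shows that
\begin{equation}
\label{weyl}
|S_N(f)|\lesssim_\epsilon N^{1+\epsilon}\Big(\frac1N+\frac1q+\frac q{N^5}\Big)^{1/16}.
\end{equation}
In degree $k$ the exponent $\frac1{16}$ becomes $2^{1-k}$. The resolution of the Main Conjecture in Vinogradov's Mean Value Theorem \cite{Wo2}, \cite{BDG} leads instead to the exponent $\frac1{k(k-1)}$, see \cite{Bo2}. This is better when $k\ge 6$, but it only gives $\frac1{20}$ when $k=5$. Heath-Brown's refinement \cite{HB} of Weyl's inequality also requires $k\ge 6$. We are not aware of any published bound that improves on \eqref{weyl} for general $\alpha$.

The situation for mean values is very different. Bourgain \cite{Bo1} proved an $L^{12}$ estimate for a curve in $\R^4$ and used it to bound the Riemann zeta function. Demeter \cite{D} extended it to a continuum of $L^{12}$ estimates, as part of the program started in \cite{DGW}. For the moment curve, Demeter's $L^{12}$ conjecture has since been verified in \cite{Gl}, and small cap decoupling is now available in all dimensions \cite{JO}. Much of the interest in these averaged forms of square root cancellation comes from the hope of turning them into pointwise bounds. Our main result does this for $S_N(f)$.

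\begin{te}
\label{main}
Assume that \eqref{dio} holds with $N^{4/3}\le q\le N^{11/3}$. Then
\begin{equation}
\label{mainest}
|S_N(f)|\lesssim_\epsilon N^{\frac{67}{72}+\epsilon}\Big(1+\frac{N^2}q+\frac q{N^3}\Big)^{1/48}.
\end{equation}
\end{te}

This saves a power of $N$ over \eqref{weyl} whenever $N^{5/3+\delta}\le q\le N^{10/3-\delta}$ with $\delta>0$. For $N^2\le q\le N^3$, the saving $N^{-1/16}$ is replaced with $N^{-5/72}$. By the theorems of Dirichlet and Roth, such a $q$ exists for all large $N$ if $\alpha$ is an irrational algebraic number. The same is true for almost every real $\alpha$.

For fifth powers we get an improvement that is uniform over the minor arcs. Let
$$Q(\alpha,N)=\min_{v\ge 1}\,\big(v+N^5\|v\alpha\|\big),$$
where the minimum is over integers.

\begin{te}
\label{powers}
For each $\alpha\in\R$ we have
$$\Big|\sum_{1\le n\le N}e(\alpha n^5)\Big|\lesssim_\epsilon \frac{N}{Q(\alpha,N)^{1/5}}+N^{\frac{14}{15}+\epsilon}.$$
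In particular, the sum is $O_\epsilon(N^{14/15+\epsilon})$ whenever \eqref{dio} holds with $N\le q\le N^4$.
\end{te}

\begin{co}
\label{frac}
For each $\alpha\in\R$ we have
$$\min_{1\le n\le N}\|\alpha n^5\|\lesssim_\epsilon N^{-\frac1{15}+\epsilon}.$$
\end{co}

The classical exponent in the last problem is $\frac1{16}$. It is due to Danicic, see \cite{Ba}.
\medskip

We will deduce Theorem \ref{main} from a counting estimate. Let $1\le P\le N$ and $L=\lfloor N/P\rfloor$. Given $A\in\R$ and a set $\Pc$ of integers in $[P,2P]$, let $\Nc(A,\Pc)$ be the number of integer tuples $(p,p',d,d',h,h')$ with
$$p,p'\in\Pc,\qquad |d|,|d'|\le 4N,\qquad |h|,|h'|\le N^2,$$
that solve the system
\begin{equation}
\label{system}
\begin{cases}
\|A(hp^3-h'p'^3)\|\le 4L^{-3}\\
\|A(hp^2d-h'p'^2d')\|\le 4L^{-2}.
\end{cases}
\end{equation}

\begin{te}
\label{spacing}
Let $P=N^{1/3}$ and $1\le K\le 3N^{2/3}$. Assume that
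\begin{equation}
\label{hyp}
\|vA\|\ge \frac1{2KN^3}\quad\text{ for all integers }\;1\le v\le \frac{N^2}{120K}.
\end{equation}
Then there is a set $\Pc$ of primes in $[P,2P]$ such that $|\Pc|\gtrsim P/\log N$ and
$$\Nc(A,\Pc)\lesssim_\epsilon KN^{\frac{10}3+\epsilon}.$$
\end{te}

There are $\sim N^3|\Pc|$ diagonal solutions, so the exponent $\frac{10}3$ cannot be lowered when $K\sim 1$.
\smallskip

Here is an informal account of how the two theorems are related. Split $\T^3=\R^3/\Z^3$ into cells with sides $L^{-1},L^{-2},L^{-3}$. The $L^{12}$ estimate for the twisted cubic says that the cubic Weyl sum of length $L$ can exceed $bL$ on roughly $b^{-12}$ cells at most. This number does not depend on $L$.

Suppose that $|S_N(f)|=N^{1-\sigma}$. Differencing twice produces $N^2$ cubic phases, whose sums have relative size $b=N^{-4\sigma}$ on average. Translating the variable raises their number to $N^3$. If they lie in different cells, we find that $48\sigma\ge 3$, and this is exactly Weyl's exponent. However, only $N^3$ of the $N^6$ cells have been used. We may trade some of this room for more phases, by restricting each sum to progressions with difference $p\sim P$. The average relative size does not decrease, there are $P$ times as many phases, and the length drops to $L=N/P$. Theorem \ref{spacing} says that for $P=N^{1/3}$ the phases are still essentially in different cells. It follows that $48\sigma\ge\frac{10}3$.

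Several ingredients are borrowed. The division of labor between a mean value estimate and a spacing problem is that of Bombieri and Iwaniec \cite{BI}, also followed in \cite{Bo1}. Differencing down to cubic sums and then applying a mean value estimate is Heath-Brown's idea \cite{HB}. Wooley \cite{Wo1} used translations to bring the cubic Vinogradov system into that argument. These two papers are the closest to ours. Shifting the variable by a product, as in $m+pl$, goes back to Vinogradov \cite{Vi} and Burgess \cite{Bu}. What we add is the use of this shift after differencing, and the solution of the resulting spacing problem.

Section \ref{s2} records the consequence of decoupling that we need, and Section \ref{s3} reduces the Weyl sum to the system \eqref{system}. Theorem \ref{spacing} is proved in Section \ref{s4}. The results on Weyl sums are derived in Sections \ref{s5} and \ref{s6}. Three elementary lemmas are postponed to Section \ref{s8}.

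Conjecture \ref{conj} remains far out of reach. We also obtain nothing new in degrees three and four, or for the zeta function. Section \ref{s7} describes the limitations of the method.

\section{Large values of cubic Weyl sums}
\label{s2}

For an integer $L\ge 1$ and $x\in\T^3$ we write
$$\Ec_L(x)=\sum_{1\le l\le L}e(lx_1+l^2x_2+l^3x_3).$$
The only deep input in our argument is the following theorem. It was first proved by efficient congruencing, and it also follows from decoupling for the twisted cubic.

\begin{te}[\cite{Wo2}, \cite{BDG}]
\label{vmvt}
We have
$$\int_{\T^3}|\Ec_L(x)|^{12}dx\lesssim_\epsilon L^{6+\epsilon}.$$
\end{te}

We use it in a discrete form, which places no condition on the first coordinates of the points.

\begin{pr}
\label{sampling}
Let $x(t)\in\T^3$ be points indexed by a finite set $\Tc$. Let $R$ be the number of pairs $(t,t')\in\Tc^2$ such that
$$\|x_3(t)-x_3(t')\|\le L^{-3},\qquad \|x_2(t)-x_2(t')\|\le L^{-2}.$$
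Then
$$\sum_{t\in\Tc}|\Ec_L(x(t))|\lesssim_\epsilon L^{1+\epsilon}|\Tc|^{5/6}R^{1/12}.$$
\end{pr}

\begin{proof}
Partition $\T^3$ into $L^6$ boxes $B$ with sides $L^{-1},L^{-2},L^{-3}$. Fix a Schwartz function $\psi$ on $\R$ with $\widehat\psi=1$ on $[-1,1]$, and let
$$\Psi(x)=\prod_{j=1}^3\;\sum_{i\in\Z}L^j\psi(L^j(x_j+i)).$$
The Fourier coefficients of $\Psi$ equal $1$ on the spectrum of $\Ec_L$, so $\Ec_L=\Ec_L*\Psi$. Since $\|\Psi\|_{L^1(\T^3)}\lesssim 1$, H\"older's inequality gives $|\Ec_L|^{12}\lesssim|\Ec_L|^{12}*|\Psi|$. The decay of $\psi$ shows that
$$\sum_B\sup_{x\in B}|\Psi(x-y)|\lesssim L^6$$
uniformly in $y$. Together with Theorem \ref{vmvt}, this yields
\begin{equation}
\label{sup}
\sum_B\sup_B|\Ec_L|^{12}\lesssim L^6\int_{\T^3}|\Ec_L|^{12}\lesssim_\epsilon L^{12+\epsilon}.
\end{equation}
Let $n_B$ be the number of $t$ with $x(t)\in B$. Then $\sum_Bn_B=|\Tc|$ and $\sum_Bn_B^2\le R$. Another application of H\"older's inequality gives
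$$\sum_Bn_B\sup_B|\Ec_L|\le\Big(\sum_Bn_B\Big)^{5/6}\Big(\sum_Bn_B^2\Big)^{1/12}\Big(\sum_B\sup_B|\Ec_L|^{12}\Big)^{1/12},$$
and it remains to insert \eqref{sup}.
\end{proof}

\section{Reduction to a spacing problem}
\label{s3}

No Diophantine assumption is made in this section.

\begin{pr}
\label{reduction}
Let $1\le P\le N$, and let $\Pc$ be a nonempty set of integers in $[P,2P]$. Then
$$|S_N(f)|^4\lesssim_\epsilon N^3+N^{4+\epsilon}\Big(\frac{\Nc(60\alpha,\Pc)}{N^6|\Pc|^2}\Big)^{1/12}.$$
\end{pr}

\begin{proof}
We write $A=60\alpha$ and $L=\lfloor N/P\rfloor$.
\\
\\
Step 1. We difference twice. For $\mathbf h=(h_1,h_2)$ let $h=h_1h_2$ and
$$g_{\mathbf h}(n)=f(n+h_1+h_2)-f(n+h_1)-f(n+h_2)+f(n).$$
This is a polynomial of the form
\begin{equation}
\label{g}
g_{\mathbf h}(n)=20\alpha hn^3+c_{\mathbf h}n^2+c'_{\mathbf h}n+c''_{\mathbf h},
\end{equation}
with real coefficients whose values will not matter. Expand $|S_N(f)|^2$, apply Cauchy--Schwarz to the sum over $h_1$, and expand again. We get
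$$|S_N(f)|^4\le 2N\sum_{|h_1|,|h_2|<N}\;\sum_{n\in I_{\mathbf h}}e(g_{\mathbf h}(n)),$$
where each $I_{\mathbf h}\subset[1,N]$ is an interval of integers, possibly empty. There are $O(N)$ pairs with $h=0$. Thus
\begin{equation}
\label{diff}
|S_N(f)|^4\lesssim N^3+N\sum_{0<|h_1|,|h_2|<N}\Big|\sum_{n\in I_{\mathbf h}}e(g_{\mathbf h}(n))\Big|.
\end{equation}
\\
Step 2. We pass to progressions. For $p\in\Pc$ and $1\le l\le L$ we have $pl\le 2N$, so
$$\sum_{n\in I_{\mathbf h}}e(g_{\mathbf h}(n))=\sum_{|m|\le 2N}1_{I_{\mathbf h}}(m+pl)\,e(g_{\mathbf h}(m+pl)).$$
We average this identity over $p$ and $l$. To remove the cutoff, write
$$1_{I_{\mathbf h}}(n)=\int_0^1b_{\mathbf h}(\theta)e(n\theta)d\theta,\qquad |b_{\mathbf h}(\theta)|\le\min(N,\|\theta\|^{-1}).$$
The majorant is independent of $\mathbf h$, and its integral is $O(\log N)$.

Let $\Tc$ be the set of all $t=(h_1,h_2,m,p)$ with
$$0<|h_1|,|h_2|<N,\qquad |m|\le 2N,\qquad p\in\Pc.$$
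Note that $|\Tc|\lesssim N^3|\Pc|$. The double sum in \eqref{diff} is
\begin{equation}
\label{shifted}
\lesssim\frac{\log N}{L|\Pc|}\;\sup_\theta\;\sum_{t\in\Tc}\Big|\sum_{1\le l\le L}e\big(g_{\mathbf h}(m+pl)+\theta pl\big)\Big|.
\end{equation}
By \eqref{g}, the absolute value equals $|\Ec_L(x(t))|$ for a point $x(t)$ with
$$x_3(t)=20\alpha hp^3,\qquad x_2(t)=Ahp^2m+p^2c_{\mathbf h}.$$
The parameter $\theta$ only enters $x_1(t)$.
\\
\\
Step 3. We estimate the number $R$ from Proposition \ref{sampling}. Fix $\mathbf h,p,\mathbf h',p'$ such that
$$\|20\alpha(hp^3-h'p'^3)\|\le L^{-3}.$$
Multiplying by $3$ gives the first inequality in \eqref{system}. We need to count the pairs $(m,m')$ with
$$\|A(hp^2m-h'p'^2m')+p^2c_{\mathbf h}-p'^2c_{\mathbf h'}\|\le L^{-2}.$$
If there is such a pair, subtract it from all the others. The differences $(d,d')$ are distinct, they have $|d|,|d'|\le 4N$, and they satisfy the second inequality in \eqref{system}.

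By the divisor bound, each nonzero $h$ arises from $O_\epsilon(N^\epsilon)$ pairs $(h_1,h_2)$. We conclude that
$$R\lesssim_\epsilon N^\epsilon\Nc(A,\Pc).$$
Combining this with \eqref{diff}, \eqref{shifted} and Proposition \ref{sampling}, we find that
$$|S_N(f)|^4\lesssim_\epsilon N^3+\frac{N^{1+\epsilon}}{|\Pc|}\,(N^3|\Pc|)^{5/6}\,\Nc(A,\Pc)^{1/12}.$$
This is the stated inequality.
\end{proof}

\begin{re}
If $\Pc=\{1\}$, the diagonal solutions force $\Nc(A,\Pc)\gtrsim N^3$. The proposition then gives nothing better than $|S_N(f)|\lesssim_\epsilon N^{15/16+\epsilon}$. The whole gain over \eqref{weyl} comes from using many values of $p$ at once.
\end{re}

\section{Proof of Theorem \ref{spacing}}
\label{s4}

It is convenient to express everything in terms of $P$. We have
$$N=P^3,\qquad L\sim P^2,\qquad K\le 3P^2,$$
and we need to prove that $\Nc(A,\Pc)\lesssim_\epsilon KP^{10+\epsilon}$. Write
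$$V_0=\frac{P^6}{120K},\qquad \delta_0=\frac1{2KP^9}.$$
Assumption \eqref{hyp} says that $\|vA\|\ge\delta_0$ for $1\le v\le V_0$. By Lemma \ref{count},
\begin{equation}
\label{X}
\sharp\{x\in\Z:\;|x|\le 6P^6,\;\|Ax\|\le P^{-9}\}\lesssim K.
\end{equation}
\\
Step 1. We choose the primes. The goal is to make sure that $Ap^2$ inherits a version of \eqref{hyp}. Call a prime $p\in[P,2P]$ bad if there are integers $k$ and $c$ with
\begin{equation}
\label{bad}
1\le k\le\frac{V_0}{\log N},\qquad |kp^2A-c|<\frac{P^2\delta_0}{\log N}.
\end{equation}
In this situation $p^2$ cannot divide $c$. Otherwise, dividing by $p^2$ would give $\|kA\|<\delta_0$, contradicting \eqref{hyp}. So if $c_0/v_0$ is the fraction $c/(kp^2)$ written in lowest terms, then $p$ divides $v_0$. Moreover,
$$1\le v_0\le\frac{4P^2V_0}{\log N},\qquad |v_0A-c_0|<\frac{P^2\delta_0}{\log N}.$$
According to Lemma \ref{primitive}, the number of reduced fractions with these two properties is
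$$\lesssim 1+\frac{P^4V_0\delta_0}{(\log N)^2}\lesssim\frac P{(\log N)^2}.$$
Each $v_0$ is at most $P^8$, so it has at most eight prime factors in $[P,2P]$. Hence there are $O(P(\log N)^{-2})$ bad primes.

We let $\Pc$ consist of the remaining primes in $[P,2P]$. The Prime Number Theorem gives $|\Pc|\gtrsim P/\log N$. For $p\in\Pc$ we define
$$Y_p=\{y\in\Z:\;|y|\le 6P^7,\;\|Ap^2y\|\le P^{-6}\}.$$
Since \eqref{bad} has no solutions, Lemma \ref{count} applies to $Ap^2$ and shows that
\begin{equation}
\label{Y}
|Y_p|\lesssim 1+P+\frac{P^7\log N}{V_0}+\frac{P^{-6}\log N}{P^2\delta_0}\lesssim KP\log N.
\end{equation}
\\
Step 2. We pass to the dual system. For fixed $p,p',d,d'$, the inequalities \eqref{system} are linear in $h$ and $h'$. We apply Lemma \ref{dual} with
$$\xi_1=Ap^3,\qquad \xi_2=Ap^2d,\qquad \xi_1'=Ap'^3,\qquad \xi_2'=Ap'^2d',$$
and with $H=P^6$, $U=L^3/4$, $W=L^2/4$. Here $H^2/(UW)\sim P^2$. Summing over $p,p',d,d'$ we get
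\begin{equation}
\label{ND}
\Nc(A,\Pc)\lesssim P^2\Dc.
\end{equation}
The number $\Dc$ counts the integer tuples $(p,p',d,d',u,w)$ with
$$p,p'\in\Pc,\qquad |d|,|d'|\le 4P^3,\qquad |u|\le P^6,\qquad |w|\le P^4,$$
for which
\begin{equation}
\label{yy}
y:=up+wd\in Y_p,\qquad y':=up'+wd'\in Y_{p'}.
\end{equation}
Note that the bound $|y|,|y'|\le 6P^7$ is automatic. Note also that $u$ is determined by $p,y,w,d$.

It remains to show that $\Dc\lesssim_\epsilon KP^{8+\epsilon}$. Eliminating $u$ from \eqref{yy} leads to the identity
\begin{equation}
\label{key}
p'y-py'=w(dp'-d'p).
\end{equation}
We distinguish cases, according to whether the two sides vanish and whether $p=p'$.
\\
\\
Case 1. Assume $p\ne p'$ and $w(dp'-d'p)\ne 0$. By \eqref{Y}, there are $O(P^2(KP\log N)^2)$ choices for $(p,p',y,y')$. The left side of \eqref{key} is then a fixed nonzero integer of size $O(P^8)$, so the divisor bound leaves $O_\epsilon(P^\epsilon)$ choices for $w$. Now $dp'-d'p$ is known, which determines $d$ modulo $p$. There are $O(P^2)$ choices for $d$, and these fix $d'$ and $u$. The contribution to $\Dc$ is $O_\epsilon(K^2P^{6+\epsilon})$.
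\\
\\
Case 2. Assume $p\ne p'$ and $w(dp'-d'p)=0$. Then $p'y=py'$, so there is an integer $x$ with
$$y=px,\qquad y'=p'x,\qquad |x|\le 6P^6.$$
By \eqref{yy}, there are integers $c,c'$ such that
$$|Ap^3x-c|\le P^{-6},\qquad |Ap'^3x-c'|\le P^{-6}.$$
It follows that $|cp'^3-c'p^3|\le 16P^{-3}<1$. Thus $cp'^3=c'p^3$, and $p^3$ divides $c$. Dividing the first inequality by $p^3$ gives $\|Ax\|\le P^{-9}$. By \eqref{X}, there are $O(KP^2)$ choices for $(p,p',x)$.

If $w=0$, there are $O(P^6)$ choices for $(d,d')$. If $w\ne 0$, then $(d,d')=(ps,p's)$ for some integer $|s|\le 4P^2$, and there are $O(P^6)$ choices for $(w,s)$. In both situations $u$ is determined. The contribution to $\Dc$ is $O(KP^8)$.
\\
\\
Case 3. Assume $p=p'$ and $w(d-d')\ne 0$. Identity \eqref{key} becomes $y-y'=w(d-d')$. There are $O(P(KP\log N)^2)$ choices for $(p,y,y')$, then $O_\epsilon(P^\epsilon)$ choices for $w$, and $O(P^3)$ choices for $d$. These fix $d'$ and $u$. The contribution to $\Dc$ is $O_\epsilon(K^2P^{6+\epsilon})$.
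\\
\\
Case 4. Assume $p=p'$ and $w(d-d')=0$. There are $O(KP^2\log N)$ choices for $(p,y)$.

If $w=0$, there are $O(P^6)$ choices for $(d,d')$. If $d=d'$, we use that
$$wd\equiv y\pmod p.$$
This congruence has at most $2p$ solutions $(w,d)$ modulo $p$, even when $p$ divides $y$. Each of them lifts to $O(P^3\cdot P^2)$ pairs in our ranges. So there are $O(P^6)$ choices for $(w,d)$. In both situations $u$ is determined, and the contribution to $\Dc$ is $O(KP^8\log N)$.
\medskip

Adding the four contributions and recalling that $K\le 3P^2$, we obtain
$$\Dc\lesssim_\epsilon P^\epsilon(KP^8+K^2P^6)\lesssim KP^{8+\epsilon}.$$
In light of \eqref{ND}, this proves Theorem \ref{spacing}.

\section{Proof of Theorem \ref{main}}
\label{s5}

Let $A=60\alpha$ and
$$K=1+\frac{N^2}q+\frac q{N^3}.$$
Our restriction on $q$ gives $K\le 3N^{2/3}$.

We first verify \eqref{hyp}. If $1\le v\le q/2$ is an integer, then $va/q$ is not an integer, and \eqref{dio} implies that
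\begin{equation}
\label{lower}
\|v\alpha\|\ge\frac1q-\frac v{q^2}\ge\frac1{2q}.
\end{equation}
Note that $N^2/K\le q\le KN^3$. So if $1\le v\le N^2/(120K)$, we have $60v\le q/2$, and therefore
$$\|vA\|\ge\frac1{2q}\ge\frac1{2KN^3}.$$

Let $P=N^{1/3}$, and let $\Pc$ be the set provided by Theorem \ref{spacing}. Then
$$\frac{\Nc(A,\Pc)}{N^6|\Pc|^2}\lesssim_\epsilon\frac{KN^{\frac{10}3+\epsilon}}{N^{\frac{20}3}}=KN^{-\frac{10}3+\epsilon}.$$
Proposition \ref{reduction} now shows that
$$|S_N(f)|^4\lesssim_\epsilon N^3+K^{1/12}N^{4-\frac5{18}+\epsilon}.$$
The second term dominates. Taking fourth roots gives \eqref{mainest}.

\section{Fifth powers}
\label{s6}

Let us write $G(\alpha)=\sum_{1\le n\le N}e(\alpha n^5)$. We need the classical major arc estimate
\begin{equation}
\label{major}
|G(\alpha)|\lesssim_\epsilon N\big(v+N^5|v\alpha-c|\big)^{-1/5}+\big(v+N^5|v\alpha-c|\big)^{1/2+\epsilon},
\end{equation}
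valid for coprime integers $c$ and $v\ge 1$ with $|v\alpha-c|\le\frac12$. It follows by combining Theorems 4.1 and 4.2 with Lemma 2.8 in \cite{Va}.

\begin{proof}[Proof of Theorem \ref{powers}]
Write $Q=Q(\alpha,N)$, and pick integers $c$ and $v\ge 1$ with $Q=v+N^5|v\alpha-c|$. They are coprime, by minimality. If $Q\le 2N^{28/15}$, the result follows from \eqref{major}.

Assume now that $Q>2N^{28/15}$. Dirichlet's theorem provides coprime $a,q$ with
$$1\le q\le N^{47/15},\qquad |q\alpha-a|\le N^{-47/15}.$$
In particular, \eqref{dio} holds. Since $Q\le q+N^{28/15}$, we must have $q>N^{28/15}$. Theorem \ref{main} gives
$$|G(\alpha)|\lesssim_\epsilon N^{\frac{67}{72}+\frac1{48}\cdot\frac2{15}+\epsilon}=N^{\frac{14}{15}+\epsilon}.$$

Finally, suppose that \eqref{dio} holds with $N\le q\le N^4$. Then \eqref{lower} shows that $Q\ge\frac12\min(q,N^5/q)\ge N/2$. Thus $NQ^{-1/5}\lesssim N^{4/5}$, and the second assertion follows.
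\end{proof}

\begin{proof}[Proof of Corollary \ref{frac}]
Fix $0<\epsilon<\frac1{15}$. Let $N$ be large in terms of $\epsilon$, and put $M=N^{\frac1{15}-\epsilon}$. Assume for contradiction that $\|\alpha n^5\|>1/M$ for all $1\le n\le N$.

Let $\psi$ be smooth and supported on $[-1,1]$, with integral $1$. By Poisson summation,
$$0=\sum_{1\le n\le N}\;\sum_{i\in\Z}\psi(M(\alpha n^5+i))=\frac1M\sum_{l\in\Z}\widehat\psi\Big(\frac lM\Big)G(l\alpha).$$
The term $l=0$ in the last sum equals $N$. The terms with $|l|>N^{1/15}$ contribute $O_\epsilon(1)$, and $\sum_l|\widehat\psi(l/M)|\lesssim M$. So there is $1\le l\le N^{1/15}$ with
$$|G(l\alpha)|\gtrsim\frac NM=N^{\frac{14}{15}+\epsilon}.$$
Theorem \ref{powers}, used with $\epsilon/2$, forces $Q(l\alpha,N)\lesssim_\epsilon M^5$. Hence $Q(l\alpha,N)\le N^{1/3}$, and there is an integer $1\le v\le N^{1/3}$ with $\|vl\alpha\|\le N^{-14/3}$. The integer $n=vl$ is at most $N^{2/5}$, and
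$$\|\alpha n^5\|\le n^4\|n\alpha\|\le N^{\frac85-\frac{14}3}<\frac1M.$$
This is a contradiction.
\end{proof}

\section{Other exponents and other degrees}
\label{s7}

The comments in this section concern the scope of the method, and are not used in the proofs.

The saving $N^{-5/72}$ is all that Proposition \ref{reduction} can deliver. Indeed, the system \eqref{system} compares $\sim N^3|\Pc|$ points in a two-dimensional torus that has $L^5$ cells. Counting the diagonal solutions and applying Cauchy--Schwarz shows that, for every choice of $P$ and $\Pc$,
$$\frac{\Nc(A,\Pc)}{N^6|\Pc|^2}\gtrsim\max\Big(\frac1{N^3P},\frac{P^5}{N^5}\Big)\ge N^{-10/3}.$$

We have made no use of the linear coefficients $x_1(t)$. Taking them into account raises the number of cells to $L^6$. An optimal spacing estimate would then allow $P=N^{3/7}$, and would save $N^{-1/14}$. The difficulty is that $x_1(t)$ depends on $h_1$ and $h_2$ separately, and not only through their product and a shift of $m$. The linear structure exploited in Step 2 of Section \ref{s4} is lost. We have not proved such an estimate.

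In degree four, one differencing already leads to cubic sums. There are then $N^2P$ phases and $(N/P)^6$ cells. Even with optimal spacing, the saving would be $N^{-3/28}$, which is weaker than Weyl's $N^{-1/8}$. Improving on Weyl's inequality for quartic sums will take a further idea.

\section{Auxiliary results}
\label{s8}

The three lemmas below are standard. We include their short proofs.

\begin{lem}
\label{count}
Let $\xi\in\R$, $V_0\ge 1$ and $0<\delta_0\le 1$. Assume that $\|v\xi\|\ge\delta_0$ for all integers $1\le v\le V_0$. Then for all $V,\delta>0$
$$\sharp\{y\in\Z:\;|y|\le V,\;\|y\xi\|\le\delta\}\lesssim 1+V\delta+\frac V{V_0}+\frac\delta{\delta_0}.$$
\end{lem}

\begin{proof}
By Dirichlet's theorem, there are coprime $b,r$ with $1\le r\le 1/\delta_0$ and $|r\xi-b|<\delta_0$. Our hypothesis forces $r>V_0$. Also, $|\xi-b/r|\le r^{-2}$. As in \eqref{lower}, we have $\|v\xi\|\ge\frac1{2r}$ for $1\le v\le r/2$. Thus each interval of length $r/2$ contains $O(1+\delta r)$ of the integers $y$ that we are counting. Their total number is
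$$\lesssim\Big(1+\frac Vr\Big)(1+\delta r),$$
and it remains to use that $V_0<r\le 1/\delta_0$.
\end{proof}

\begin{lem}
\label{primitive}
Let $\xi\in\R$ and $V,\delta>0$. There are at most $1+4V\delta$ pairs of coprime integers $(c,v)$ with $1\le v\le V$ and $|v\xi-c|\le\delta$.
\end{lem}

\begin{proof}
The points $(v,v\xi-c)$ belong to a lattice of covolume $1$. They lie in the rectangle $[0,V]\times[-\delta,\delta]$, on distinct rays from the origin. Order them by slope. Any two consecutive points span, together with the origin, a triangle of area at least $\frac12$. These triangles have disjoint interiors, and they are contained in the rectangle, whose area is $2V\delta$.
\end{proof}

\begin{lem}
\label{dual}
Let $\xi_1,\xi_2,\xi_1',\xi_2'\in\R$ and $H,U,W\ge 1$. Let $n_1$ be the number of $(h,h')\in\Z^2$ with
$$|h|,|h'|\le H,\qquad \|\xi_1h-\xi_1'h'\|\le\frac1U,\qquad \|\xi_2h-\xi_2'h'\|\le\frac1W.$$
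Let $n_2$ be the number of $(u,w)\in\Z^2$ with
$$|u|\le U,\qquad |w|\le W,\qquad \|u\xi_1+w\xi_2\|\le\frac1H,\qquad \|u\xi_1'+w\xi_2'\|\le\frac1H.$$
Then
$$n_1\lesssim\frac{H^2}{UW}\,n_2.$$
\end{lem}

\begin{proof}
Fix a Schwartz function $\phi\ge 1_{[-1,1]}$ whose Fourier transform is supported in $[-1,1]$. Then
$$n_1\le\sum_{h,h',i,j\in\Z}\phi\Big(\frac hH\Big)\phi\Big(\frac{h'}H\Big)\phi\big(U(\xi_1h-\xi_1'h'+i)\big)\phi\big(W(\xi_2h-\xi_2'h'+j)\big).$$
Poisson summation in $i$ and $j$ turns the right side into
$$\frac1{UW}\sum_{u,w\in\Z}\widehat\phi\Big(\frac uU\Big)\widehat\phi\Big(\frac wW\Big)F(u\xi_1+w\xi_2)\,F(-u\xi_1'-w\xi_2'),$$
where
$$F(\xi)=\sum_{h\in\Z}\phi\Big(\frac hH\Big)e(h\xi)=H\sum_{i\in\Z}\widehat\phi(H(i-\xi)).$$
The function $F$ is $O(H)$, and it vanishes unless $\|\xi\|\le 1/H$. So at most $n_2$ terms are nonzero, and each of them is $O(H^2)$.
\end{proof}

\end{document}
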